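# Higher derivatives of representation densities and $p$-adic shtukas

Claude

*Autonomous unpublished manuscript*

## Introduction.

Kudla and Rapoport [12] expressed the intersection numbers of special cycles on Drinfeld's $p$-adic upper half plane through the first derivative of a representation density. Bad reduction forced them to add correction terms, coming from a nonstandard section which the geometry determines only to first order. For unramified unitary groups, the formula conjectured in [13] was proved by Li and Zhang [15] in the case of good reduction. For maximal parahoric level it was proved by Luo [16], after work of Sankaran [18], Cho [2] and Cho–He–Zhang [3]. See [4], [9] for further recent cases.

All these results concern the first derivative. Over function fields, Feng, Yun and Zhang [7], following [24], have interpreted the derivative of any order $r$ as an intersection number on a moduli stack of shtukas with $r$ legs. They remark that they do not know how to formulate an analogue over number fields, where no such stacks are known for $r>1$.

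At a single prime the moduli spaces do exist: they are Scholze's spaces of $p$-adic shtukas [20]. In this paper we attach intersection numbers to their special cycles and show that these numbers give the derivatives of all orders of hermitian representation densities. This holds in every dimension, for every $p$, and at the level of a vertex lattice of any type.

Let $F_0/\mathbb Q_p$ be a finite extension with uniformizer $\pi$ and residue field $\mathbb F_q$. Let $F$ be its unramified quadratic extension (put $\eta=-1$) or $F_0\times F_0$ (put $\eta=1$). Let $L$ be an integral hermitian $O_F$-lattice of rank $n$, with Gram matrix
$$T_0=\operatorname{diag}(\pi^{\lambda_1},\dots,\pi^{\lambda_n}),\qquad d=\textstyle\sum\lambda_j .$$
For $0\le h\le n$ and $r\ge0$, the lattice $L$ defines a special cycle $\mathcal Z^r_h(L)$ in the space of unitary shtukas of type $h$ with $r$ legs. It has expected dimension zero, but its actual dimension is often large. We realize it as an open and closed part of the intersection of a Hecke correspondence with the graph of Frobenius on a smooth diamond $M$. Its $\ell$-adic intersection multiplicity is denoted by $\operatorname{Int}^r_h(L)$.

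Let $Q$ be a module of type $\lambda$ over a discrete valuation ring whose residue field has $t$ elements. Let $N_{h,i}(\lambda;t)$ be the number of pairs of submodules $Q'\subset Q''\subset Q$ such that $Q'$ has length $i$ and $Q''/Q'$ is semisimple of length $h$. This is a polynomial in $t$ [17, II.4].

**Theorem A.** *For all $r\geq 0$,*
$$\operatorname{Int}^r_h(L)=\sum_{i=0}^{d-h}\eta^i\,(d-h-2i)^r\,N_{h,i}(\lambda;\eta q).$$
*In particular, it is an integer independent of $\ell$.*

Now put $t=\eta q$ and $L_j=\langle1\rangle^{n-j}\perp\langle\pi\rangle^j$. Let $\alpha_j(X,L)$ be the polynomial whose value at $X=t^{-k}$ is the representation density $\alpha(L_j\perp\langle1\rangle^k,L)$. Define $\operatorname{Den}_h(X,L)$ by the triangular system
$$\alpha_j(X,L)=\sum_{h=0}^{j}(\eta X)^h\prod_{i=0}^{h-1}(t^j-t^i)\prod_{i=h+1}^{n}(1-t^{j-i}X)\;\operatorname{Den}_h(X,L),\qquad 0\le j\le n.\tag{0.1}$$
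Thus $\operatorname{Den}_0$ is the normalized Siegel series, and $\operatorname{Den}_h$ is a combination of $\alpha_0,\dots,\alpha_h$ with coefficients independent of $L$.

**Theorem B.** *For all $r\ge0$,*
$$\operatorname{Int}^r_h(L)=\frac1{(\log q)^r}\Big(\frac d{ds}\Big)^r\Big|_{s=0}\Big(q^{(d-h)s}\operatorname{Den}_h(q^{-2s},L)\Big).$$

For $r=1$, $\eta=-1$ and $p$ odd, $\operatorname{Int}^1_h(L)$ is the usual intersection number on the Rapoport–Zink space, counted once for each of the two signatures (Corollary 6.3). Taking all $r$ together determines the correction terms to every order in $s$. So, in the unitary setting, the geometry singles out one nonstandard section, where the first derivative left a choice.

Theorem B has the following global consequence. Let $E/E_0$ be a quadratic extension of number fields, and let $\Sigma$ be a finite set of places of $E_0$ containing the archimedean and the ramified ones. Choose types $h_v$ for $v\notin\Sigma$, almost all zero. Let $T\in\operatorname{Herm}_n(E)$ be nonsingular and integral outside $\Sigma$. Let $\mathcal W_T(s)$ be the normalized factor outside $\Sigma$ of the $T$-th Fourier coefficient of the corresponding Eisenstein series on $U(n,n)$, see (7.1).

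**Theorem C.** *For all $r\ge0$,*
$$\mathcal W_T^{(r)}(0)=\sum_{v_1,\dots,v_r\notin\Sigma}\log q_{v_1}\cdots\log q_{v_r}\prod_{v\notin\Sigma}\operatorname{Int}^{r_v}_{h_v}(T_v),\qquad r_v=\#\{j:\ v_j=v\}.$$

The definition of $\operatorname{Int}^r_h$ calls for a comment. Over function fields one can intersect $n$ special cycles on the stack of shtukas, or one can intersect a Hecke correspondence with the graph of Frobenius on a Hitchin space. It is a theorem of [7, §§8–10] that the results agree. We take the second description as the definition, with $M$ in the role of the Hitchin space. We do not construct classes of individual special cycles on the $p$-adic shtuka space itself. The agreement with the classical number for $r=1$ is deduced from [15], [16], and is not a new proof of their theorems.

The use of a Hitchin space and of a trace formula is taken from [24] and [7]. In place of the perverse sheaves of [7] we calculate directly with tautological classes, and this method also covers bad reduction. The action of $\mathfrak{gl}_2$ which appears is modelled on Ginzburg's [8]. The link between hermitian forms and Hall polynomials at $-q$ goes back to Hironaka [10]; see also [21].

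Section 1 defines the special cycles. Section 2 develops the intersection theory that we need, and section 3 defines the intersection numbers. Sections 4 and 5 prove Theorem A. Sections 6 and 7 prove Theorems B and C.

**Contents**

1. Moduli of $p$-adic shtukas and their special cycles
2. Intersection calculus for modifications
3. Definition of the intersection numbers
4. The cohomology of the central fibre
5. Computation of intersection numbers
6. Intersection numbers and representation densities
7. Intersection numbers and Fourier coefficients

**Notation.**

- $O$ is the ring of integers of $F_0$. The completed maximal unramified extension is $\breve F_0$, with integers $\breve O$ and Frobenius $\sigma$.
- $C$ is a completed algebraic closure of $\overline{\mathbb F}_q((\varpi))$. All v-sheaves are defined on perfectoid spaces over $C$.
- $\Lambda=\mathbb Z/\ell^a$, where $\ell\ne p$ is a prime with $\ell>\max(d,2)$. Cohomology has coefficients in $\Lambda$ unless otherwise indicated. Tate twists are trivialized.

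## §1. Moduli of $p$-adic shtukas and their special cycles

For $S=\operatorname{Spa}(R,R^+)$ let $\mathcal Y_S=\operatorname{Spa}W_O(R^+)\setminus\{[\varpi]=0\}$, with Frobenius $\varphi$. "Near $\infty$" means on the region $|[\varpi]|\le|\pi|^N$, for $N$ large. Put
$$\operatorname{Div}^1=\operatorname{Spd}O\times\operatorname{Spd}C=\mathcal Y_C^{\diamondsuit},\qquad \operatorname{Div}^m=(\operatorname{Div}^1)^m/\mathfrak S_m .$$
Points of $\operatorname{Div}^m(S)$ are Cartier divisors on $\mathcal Y_S$ [6, VI.1]. We write $0$ for the divisor $\pi=0$. A *modification of degree $m$* is an inclusion $\mathcal E'\subset\mathcal E$ of vector bundles of rank $n$ whose determinant has divisor in $\operatorname{Div}^m(S)$.

A *pair of type $h$* is a modification $\mathcal A\subset\mathcal B$ such that $\mathcal B/\mathcal A$ is a vector bundle of rank $h$ on the divisor $0$. Since $O_F\otimes\breve O=\breve O\times\breve O$, this is the same as a hermitian bundle $\mathcal A\oplus\mathcal B^\vee$ of type $h$. Its Frobenius pullback is
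$${}^\varphi(\mathcal A,\mathcal B)=(\varphi^*\mathcal A,\varphi^*\mathcal B)\ \text{ if }\eta=1,\qquad {}^\varphi(\mathcal A,\mathcal B)=(\varphi^*\mathcal B^\vee,\varphi^*\mathcal A^\vee)\ \text{ if }\eta=-1 .$$
An *elementary modification* $(\mathcal A,\mathcal B)\subset(\mathcal A',\mathcal B')$ consists of compatible modifications $\mathcal A\subset\mathcal A'$ and $\mathcal B\subset\mathcal B'$ of degree one. They have the same divisor, called the *leg*.

Let $\mathbb V=L\otimes\mathbb Q$. Then $\mathbb V\otimes_{F_0}\breve F_0=V\oplus V^\vee$, and we write $x=(x',x'')$ for $x\in\mathbb V$. The map $1\otimes\sigma$ preserves the two summands if $\eta=1$ and interchanges them if $\eta=-1$.

**Definition 1.1.** An $S$-point of $\operatorname{Sht}^r_h$ consists of

1. pairs $(\mathcal A_j,\mathcal B_j)$ of type $h$, for $0\le j\le r$;
2. for $1\le j\le r$, an elementary modification $(\mathcal A_{j-1},\mathcal B_{j-1})\subset(\mathcal A_j,\mathcal B_j)$ (sign $+$), or one in the opposite direction (sign $-$);
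3. an isomorphism $(\mathcal A_r,\mathcal B_r)\simeq{}^\varphi(\mathcal A_0,\mathcal B_0)$;
4. an isomorphism $\mathcal A_0\simeq V\otimes\mathcal O$ near $\infty$, under which 3. becomes $1\otimes\sigma$.

For $x\in\mathbb V$, the *special cycle* $\mathcal Z^r_h(x)$ is the locus where $x'$ extends to a section of every $\mathcal A_j$ and $x''$ extends to a section of every $\mathcal B_j^\vee$. Put $\mathcal Z^r_h(L)=\bigcap_{x\in L}\mathcal Z^r_h(x)$.

These are the iterated shtukas of [20, Lecture 23] for a unitary group, with legs of type $\pm(1,0,\dots,0)$ moving over all of $\operatorname{Spd}O$. For $r=1$ and $\eta=-1$, the two signs correspond to the signatures $(1,n-1)$ and $(n-1,1)$.

Let $x_1,\dots,x_n$ be a basis of $L$ with Gram matrix $T_0$. We use the $x_j''$ as coordinates on $V$, so that the $x'_j$ are the columns of $T_0$. For $\eta=-1$ the Frobenius pullback is then identified with $(\varphi^*(T_0\mathcal B^\vee),\varphi^*(T_0\mathcal A^\vee))$.

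**Proposition 1.2.** *$\mathcal Z^r_h(L)$ is the functor of chains of pairs related by elementary modifications, such that*
$$T_0\mathcal O^n\subset\mathcal A_j\subset\mathcal B_j\subset\mathcal O^n,\qquad(\mathcal A_r,\mathcal B_r)={}^\varphi(\mathcal A_0,\mathcal B_0).\tag{1.1}$$
*All its legs are equal to $0$, and it is the v-sheaf attached to a perfect projective $\overline{\mathbb F}_q$-scheme.*

*Proof.* A section of a vector bundle on $\mathcal Y_S$ which vanishes near $\infty$ is zero; this is checked at geometric points of $S$, where $\mathcal Y_S$ is a connected curve. On $\mathcal Z^r_h(L)$ the $x'_i$ and $x''_i$ give maps $\mathcal O^n\to\mathcal A_j\subset\mathcal B_j\to\mathcal O^n$. Near $\infty$ the composite is $T_0$, and the maps are compatible with 2. and 3. Hence the same is true everywhere, which gives (1.1). Conversely, a chain (1.1) carries an evident isomorphism 4.

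The legs are contained in the divisor of $\det T_0=\pi^d$. The completion of $\mathcal Y_S$ along $0$ is $W_O(R)$, so by Beauville–Laszlo gluing the chains are chains of $W_O(R)$-lattices. These form a closed subscheme of a product of Witt vector affine Grassmannians, with bounded relative position. Such a scheme is perfect and projective [25], [1]. ∎

## §2. Intersection calculus for modifications

We use the six operations for diamonds [19]. *Smooth of dimension $e$* means $\ell$-cohomologically smooth with dualizing complex locally isomorphic to $\Lambda[2e]$. An *orientation* is a global isomorphism of this kind. If $i$ is a closed immersion of codimension $c$ between spaces smooth over a common base, then $i^!\Lambda$ is locally $\Lambda[-2c]$. We refer to this formal fact as *purity*. We also use the following results.

- Smoothness is v-local on the target, smooth maps are open, and a quasi-compact smooth diamond over $C$ has finite cohomology groups [19, §23]. A perfect projective scheme has the same cohomology as its v-sheaf over $C$ [19, §27].
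- $\operatorname{Div}^1$ is smooth of dimension one [6, IV.2.34]. Universal local acyclicity is preserved by proper direct images [6, IV.2]. A compactifiable map of locally spatial diamonds, locally of finite transcendence dimension, is smooth if $\Lambda$ is universally locally acyclic and the dualizing complex is invertible [6, IV.2.33].
- The functor $\operatorname{Quot}_m(\mathcal E)$ of modifications $\mathcal E'\subset\mathcal E$ of degree $m$ is proper over $S\times\operatorname{Div}^m$, and representable in spatial diamonds of finite transcendence dimension. It is a Schubert variety in the Beilinson–Drinfeld Grassmannian [20, Lecture 20], [6, VI.2].

We first orient $\operatorname{Div}^1$. Let $\theta\in H^2_0(\operatorname{Div}^1)$ be the Kummer class of $\pi$. This group is free of rank one by purity. After adjoining $\pi^{1/p^\infty}$ and tilting, $\theta$ becomes the class of the origin in an open disc. So $\theta$ is a generator. The Kummer class of the universal divisor is, by purity, a section of a local system of rank one on the connected space $\operatorname{Div}^1$. It generates at $0$, hence everywhere. This gives an orientation for which every divisor in $\operatorname{Div}^1(S)$ has degree one.

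The space $\mathbb P(\mathcal E)=\operatorname{Quot}_1(\mathcal E)$ is a $\mathbb P^{n-1}$-bundle over $S\times\operatorname{Div}^1$. It is therefore smooth of dimension $n$ over $S$, and oriented. Let $\mathcal L$ be its tautological quotient, $\zeta=c_1(\mathcal L)$, and $\Theta\subset\mathbb P(\mathcal E)$ the fibre over $0$.

A *transfer* for a proper map $f$ is a morphism $Rf_*\Lambda\to\Lambda$, or equivalently a class in $H^0(f^!\Lambda)$. Transfers can be composed and pulled back. We write $f_*$ for the induced map on cohomology.

Let $\mathcal E'\subset\mathcal E$ be a modification of degree $m$. Let $\mathbb P(\mathcal E/\mathcal E')\subset\mathbb P(\mathcal E)$ be the locus of those $\mathcal E''$ which contain $\mathcal E'$. It is proper over $S$, and it is the zero locus of the tautological section of the rank $n$ bundle $\mathcal E'^\vee\otimes\mathcal L$. The Euler class of this section, with its support, is a transfer for
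$$f:\mathbb P(\mathcal E/\mathcal E')\longrightarrow S,\tag{2.1}$$
compatible with base change. If the divisor of the modification is multiplicity free, then near each of its points the inclusion is $\operatorname{diag}(\xi,1,\dots,1)$, with $\xi$ a local equation. In that case $f$ is finite étale of degree $m$ and the transfer is the usual trace.

The space of all chains $\mathcal E_0\subset\dots\subset\mathcal E_m=\mathcal E$ with steps of degree one is a tower of projective bundles. It is smooth, hence open, over $S\times(\operatorname{Div}^1)^m$, and it surjects onto $\operatorname{Quot}_m(\mathcal E)$. So the multiplicity free locus is dense in $\operatorname{Quot}_m(\mathcal E)$, and $f_*1=m$ always holds. Let $\operatorname{Fl}(\mathcal E/\mathcal E')\to S$ be the space of chains with $\mathcal E_0=\mathcal E'$. It is a tower of maps (2.1), so it has a transfer which sends $1$ to $m!$. For $m<\ell$, pullback to $\operatorname{Fl}(\mathcal E/\mathcal E')$ is therefore injective on cohomology.

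The next proof uses smallness, as in [14].

**Proposition 2.1.** *For $m<\ell$, $\operatorname{Quot}_m(\mathcal E)$ is smooth of dimension $nm$ over $S$.*

*Proof.* Write $g:B=\operatorname{Quot}_m(\mathcal E)\to S$, and let $B^\circ$ be the multiplicity free locus. It has a finite étale cover by an open subset of $\mathbb P(\mathcal E)^m$, and so carries a product orientation. We show by induction on $m$ that $B$ is smooth and that this orientation extends to $B$. The cases $m\le1$ are clear.

Let $f:H\to B$ be the map (2.1) for the universal modification. Then $H$ is $\operatorname{Quot}_{m-1}(\mathcal E'')$ over $\mathbb P(\mathcal E)$, so it is smooth of dimension $nm$ and oriented. Put $K=Rf_*\Lambda$ and $\Omega=g^!\Lambda[-2nm]$. The unit $u:\Lambda\to K$ and the transfer $\tau:K\to\Lambda$ satisfy $\tau u=m$. So $\Lambda$ is a summand of $K$ and is universally locally acyclic over $S$. The orientation of $H$ gives $R\mathcal Hom(K,\Omega)=K$. We obtain dual maps $u^\vee:K\to\Omega$ and $\tau^\vee:\Omega\to K$ with $u^\vee\tau^\vee=m$.

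We claim that $u\tau=\tau^\vee u^\vee$. This holds over $B^\circ$, where $u^\vee=\tau$ and $\tau^\vee=u$. Now
$$\operatorname{End}K=H^0(H\times_BH,\operatorname{pr}_2^!\Lambda),$$
and $H\times_BH$ is the union of the diagonal and the open set $H'$ where $\mathcal E_1''\ne\mathcal E_2''$. The latter is $\operatorname{Quot}_{m-2}(\mathcal E_1''\cap\mathcal E_2'')$ over the complement of the diagonal in $\mathbb P(\mathcal E)^2$. It is therefore smooth of dimension $nm$, and $\operatorname{pr}_2^!\Lambda$ is a local system on it. The cohomology with support in the diagonal is $H^0(H,\Lambda)$. So $\operatorname{End}K$ is an extension of a group of sections of a local system on $H'$ by $H^0(H,\Lambda)$. The preimage of $B^\circ$ is dense in $H'$ and in $H$, by the argument with chains given above. Hence restriction to $B^\circ$ is injective on $\operatorname{End}K$, and the claim follows.

By the claim, $m^{-1}u^\vee u:\Lambda\to\Omega$ is an isomorphism, with inverse $m^{-1}\tau\tau^\vee$. It extends the orientation of $B^\circ$. Now apply the criterion for smoothness. ∎

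Suppose next that the divisor of $\mathcal E'\subset\mathcal E$ is $m\cdot0$, with $m<\ell$. On $\operatorname{Fl}(\mathcal E/\mathcal E')$ the quotients $\mathcal L_j=\mathcal E_j/\mathcal E_{j-1}$ are line bundles. We call the classes $x_j=c_1(\mathcal L_j)$ the *roots* of $\mathcal E/\mathcal E'$.

**Lemma 2.2.** *(i) For every symmetric polynomial $P$, the class $P(x_1,\dots,x_m)$ comes from a unique class $P(\mathcal E/\mathcal E')\in H^*(S)$.*

*(ii) If $P$ is symmetric in its first $m-1$ variables, then the transfer (2.1) satisfies*
$$f_*P(\mathcal E''/\mathcal E';\zeta)=\sum_{j}P(x_1,\dots,\widehat{x_j},\dots,x_m;x_j).$$

*Proof.* It suffices to show that $f_*\zeta^k$ pulls back to $\sum_jx_j^k$. Indeed, the power sums generate the symmetric polynomials because $m<\ell$, which gives (i). A polynomial as in (ii) is a polynomial in its last variable with symmetric coefficients, so (ii) then follows from the projection formula.

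We may thus assume that a chain $(\mathcal E_j)$ is given over $S$. Let $s_j$ be the tautological section of $\mathcal E_j^\vee\otimes\mathcal L$ on $\mathbb P(\mathcal E)$. The section $s_m$ vanishes nowhere. Let $\mathcal K_j=\mathcal E_{j-1}/\pi\mathcal E_j$, a bundle of rank $n-1$ on $S$. The restriction of $s_{j-1}$ to $i:\Theta\hookrightarrow\mathbb P(\mathcal E)$ is a section $\bar s_j$ of $\mathcal K_j^\vee\otimes\mathcal L$. The Euler classes with supports satisfy
$$e(s_{j-1})=e(s_j)+i_*e(\bar s_j).\tag{2.2}$$
To see this, replace $s_j$ by the universal section on the total space of $\mathcal E_j^\vee\otimes\mathcal L$. The zero locus of $s_{j-1}$ is then a union of two smooth subspaces of codimension $n$, with smooth intersection of codimension $n+1$. By purity its local cohomology sheaves vanish in degrees below $2n$, so (2.2) can be checked locally. Locally $s_j=(f_1,\dots,f_n)$ and $s_{j-1}=(\pi f_1,f_2,\dots,f_n)$. The Euler class is the product of the Kummer classes of the coordinates, and the Kummer class of $\pi f_1$ is the sum of those of $\pi$ and $f_1$. This proves (2.2).

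Summing over $j$, and using that $\theta$ has degree one, we obtain
$$f_*\zeta^k=\sum_j\int_{\Theta/S}\zeta^k\,c_{n-1}(\mathcal K_j^\vee\otimes\mathcal L).$$
Both $\mathcal E_j/\pi$ and $\mathcal E_{j-1}/\pi$ have a filtration with graded pieces $\mathcal K_j$ and $\mathcal L_j$. Hence $c(\mathcal E/\pi)=c(\mathcal K_j)(1+x_j)$ for every $j$. The projective bundle relation on $\Theta$ therefore reads $(\zeta-x_j)\,c_{n-1}(\mathcal K_j^\vee\otimes\mathcal L)=0$. So the $j$-th term equals $x_j^k$. ∎

Pulling back to chains shows that the power sums $p_k(\mathcal E/\mathcal E')$ are additive under composition of modifications, in total degree less than $\ell$. It also shows that duality multiplies the roots by $-1$, and that $\varphi^*$ multiplies them by $q$.

## §3. Definition of the intersection numbers

From now on put $m=d-h$. If $m<0$, then $\mathcal Z^r_h(L)$ is empty and we put $\operatorname{Int}^r_h(L)=0$. We assume $m\geq0$ until the end of §5.

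We enlarge (1.1) by letting the matrix $T_0$ move. Let $A(S)$ be the set of pairs $(D,T)$, where $D\in\operatorname{Div}^d(S)$ has ideal $\mathcal I$, and $T\in M_n(\mathcal O/\mathcal I^2)$ is a matrix whose determinant generates $\mathcal I/\mathcal I^2$. The preimage $\mathcal E_T\subset\mathcal O^n$ of the image of $T$ is a modification with divisor $D$. Let $M_i(S)$ be the set of $(D,T,\mathcal A,\mathcal B)$, where $(\mathcal A,\mathcal B)$ is a pair of type $h$ and
$$\mathcal E_T\subset\mathcal A\subset\mathcal B\subset\mathcal O^n\tag{3.1}$$
are modifications of degrees $i$, $h$, $m-i$. Put $M=\coprod_{i=0}^mM_i$. Let $a_0=(d\cdot0,T_0)\in A$, and let $Y=\coprod Y_i$ be the fibre of $M$ over $a_0$. As in Proposition 1.2, $Y$ comes from a perfect projective scheme.

**Lemma 3.1.** *$M$ is partially proper and smooth of pure dimension over $C$, and $M\to A$ is proper.*

*Proof.* Choose successively $\mathcal B\in\operatorname{Quot}_{m-i}(\mathcal O^n)$, then $\mathcal A$ in a Grassmann bundle of $\mathcal B/\pi\mathcal B$, then $\mathcal E\in\operatorname{Quot}_i(\mathcal A)$. By Proposition 2.1 the space of these triples is smooth of dimension $nm+h(n-h)$. It is proper over $\operatorname{Div}^d$, hence over $\operatorname{Quot}_d(\mathcal O^n)$. Its base change to $A$ is $M_i$, which proves the last assertion.

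A matrix $T$ with $\mathcal E_T=\mathcal E$ is an $n$-tuple of generators of $\mathcal E/\mathcal I^2\mathcal O^n$. Being a tuple of generators is an open condition. The sheaf of sections of $\mathcal E/\mathcal I^2\mathcal O^n$ is v-locally a successive extension of $2nd-d$ affine lines, so it is smooth. Finally, all these functors are separated and do not depend on $R^+$. ∎

Pullback by $\varphi$ defines an automorphism $\operatorname{Fr}$ of $M$ over $C$. There is also an involution
$$\iota(D,T,\mathcal A,\mathcal B)=(D,{}^tT,\mathcal B^\perp,\mathcal A^\perp),\qquad\mathcal A^\perp=\{y\in\mathcal O^n:\ {}^ty\,T^{-1}\mathcal A\subset\mathcal O\}.$$
It is well defined because $T$ modulo $\mathcal I^2$ determines $T^{-1}$ modulo $M_n(\mathcal O)$ near $D$. For a lift of $T$ near $D$ we have $\mathcal A^\perp={}^tT\mathcal A^\vee$. Put $\Phi=\operatorname{Fr}$ if $\eta=1$, and $\Phi=\operatorname{Fr}\circ\iota$ if $\eta=-1$. It covers an automorphism of $A$, again denoted by $\Phi$, which fixes $a_0$.

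Let $\operatorname{Hk}^+\subset M\times_AM$ be the space of elementary modifications $(\mathcal A_0,\mathcal B_0)\subset(\mathcal A_1,\mathcal B_1)$, and let $\operatorname{Hk}^-$ be its transpose. To define the fundamental class of $\operatorname{Hk}^+$, fix the second point $(\mathcal A_1,\mathcal B_1)\in M$. Let $\widetilde{\mathbb P}\to M$ parametrize all elementary modifications $(\mathcal A_0,\mathcal B_0)\subset(\mathcal A_1,\mathcal B_1)$, with no condition involving $\mathcal E_T$. Forgetting $\mathcal B_0$ gives a proper map $b:\widetilde{\mathbb P}\to\mathbb P(\mathcal A_1)$, and
$$\operatorname{Hk}^+=b^{-1}\big(\mathbb P(\mathcal A_1/\mathcal E_T)\big).$$

**Lemma 3.2.** *The map $b$ has a unique transfer with $b_*1=1$.*

*Proof.* If the leg is not $0$, then $\mathcal A_0$ determines $\mathcal B_0$. If the leg is $0$, then at a geometric point $\mathcal B_0/\mathcal A_0$ is a submodule of length $h$ of $\mathcal B_1/\mathcal A_0$, killed by $\pi$. There is exactly one such submodule unless $\pi\mathcal B_1\subset\mathcal A_0$. So $b$ is an isomorphism outside the locus $W$ where $\pi\mathcal B_1\subset\mathcal A_0$, and it is a $\mathbb P^h$-bundle over $W$.

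The locus $W$ is a $\mathbb P^{n-h-1}$-bundle over $M$, of codimension $h+1$ in $\mathbb P(\mathcal A_1)$. The cone $\mathcal C$ of $\Lambda\to Rb_*\Lambda$ has cohomology sheaves $\Lambda_W$ in degrees $2,4,\dots,2h$. By purity, $\operatorname{Hom}(\mathcal C,\Lambda)=\operatorname{Hom}(\mathcal C,\Lambda[1])=0$. Hence $\operatorname{Hom}(Rb_*\Lambda,\Lambda)=\operatorname{Hom}(\Lambda,\Lambda)$. ∎

Composing with (2.1), we get a transfer for $\operatorname{pr}_2:\operatorname{Hk}^+\to M$. Over a dense open subset this map is finite étale and the transfer is the usual trace. We transport it by $\iota$ to $\operatorname{Hk}^-$.

Let $\operatorname{Hk}=\operatorname{Hk}^+\amalg\operatorname{Hk}^-$. Let $\operatorname{Hk}^r$ be the $r$-fold composite of this correspondence, with end points $c_0,c_r:\operatorname{Hk}^r\to M$. The map $c_r$ has the composite transfer. By Proposition 1.2,
$$\mathcal Z^r_h(L)=\{z\in\operatorname{Hk}^r:\ c_r(z)=\Phi c_0(z),\ z\text{ lies over }a_0\}.\tag{3.2}$$

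**Lemma 3.3.** *There is a decreasing family of quasi-compact open subsets $V_\rho\subset A$, indexed by $\rho\in\mathbb Q_{>0}$, with the following properties.*

*(i) $\bigcap V_\rho=a_0$ and $\Phi(V_\rho)=V_{q\rho}$.*

*(ii) For $\rho'>\rho$, the closure of $V_{\rho'}$ lies in $V_\rho$.*

*(iii) For each $c\in\mathbb Q_{>0}$ there is an automorphism of $C$ over $\overline{\mathbb F}_q$ whose action on $A$ carries every $V_\rho$ to $V_{c\rho}$.*

*Proof.* Locally in the v-topology, $D$ is defined by $\xi=\xi_1\cdots\xi_d$, where each $W_O(R^+)/\xi_j$ is the ring $R_j^{\sharp+}$ of an untilt. Let $\mathcal O_{2D}^+\subset\mathcal O/\mathcal I^2$ be the subsheaf given by $W_O(R^+)/\xi^2$. The evident filtration exhibits it as a successive extension of closed unit discs, inside the corresponding extension of affine lines. So it is open, it is quasi-compact over $\operatorname{Div}^d$, and $\bigcap_\rho[\varpi^\rho]\mathcal O^+_{2D}=0$. Define $V_\rho$ by the condition
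$$T-T_0\in[\varpi^\rho]\,M_n(\mathcal O^+_{2D}).\tag{3.3}$$

At a geometric point satisfying (3.3), a suitable lift of $T$ has determinant congruent to $\pi^d$ modulo $[\varpi^\rho]$. By the factorization of primitive elements [5, ch. 2], this determinant has exactly $d$ zeros. They lie in the quasi-compact region $|\pi|^d\le|[\varpi^\rho]|$. So $V_\rho$ is cut out by the closed condition $\det T\in\mathcal I$ in the quasi-compact space of all $(D,T)$ which satisfy (3.3) and have $D$ in this region. This proves quasi-compactness and the first part of (i). The second part holds because $\varphi[\varpi]=[\varpi^q]$ and ${}^tT_0=T_0$.

The closure of $V_{\rho'}$ consists of the specializations of its points. Since $\varpi^{\rho'-\rho}R^\circ\subset R^+$, we get (ii). For (iii), note that $A$ is a base change from $\overline{\mathbb F}_q$, and that $\varpi\mapsto\varpi^{c}$ extends to a continuous automorphism of $C$. ∎

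By (i), $a_0$ is the only fixed point of $\Phi$ in $V_1$. So (3.2) is open and closed in the locus $c_r=\Phi c_0$. It is also proper.

Let $\omega$ be the dualizing complex of $M$. The diagonal is a section of the smooth map $\operatorname{pr}_1$, so it has a canonical class $\delta\in H^0_\Delta(M\times M,\operatorname{pr}_2^*\omega)$.

**Definition 3.4.** Let $[\mathcal Z]$ be the component of $(\Phi c_0,c_r)^*\delta$ supported on $\mathcal Z^r_h(L)$. We put
$$\operatorname{Int}^r_h(L)=\int_Mc_{r*}[\mathcal Z]\in\Lambda .$$

This is the intersection multiplicity, along $\mathcal Z^r_h(L)$, of $\operatorname{Hk}^r$ with the graph of $\Phi$. No orientation of $M$ is involved. The numbers are compatible as $a$ varies, and define an element of $\mathbb Z_\ell$.

## §4. The cohomology of the central fibre

Let $Q$ be an $\breve O$-module of finite length. For $\nu=(\nu_1,\dots,\nu_e)$, let $X_\nu(Q)$ be the perfect projective scheme of chains of submodules $0=Q_0\subset\dots\subset Q_e=Q$ such that $Q_j/Q_{j-1}$ is killed by $\pi$ and has rank $\nu_j$. In equal characteristic, results of the following kind are due to Spaltenstein [22] and Hotta–Springer [11].

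**Lemma 4.1.** *$H^*(X_\nu(Q))$ is free over $\Lambda$, and is generated as a ring by the Chern classes of the bundles $Q_j/Q_{j-1}$.*

*Proof.* We use induction on $e$. Let $\mathcal R$ be the subring generated by these classes. Let $g:X_\nu(Q)\to\operatorname{Gr}$ be the map to the Grassmannian of $Q[\pi]$ given by $Q_1$. Choose a complete flag in $Q[\pi]$ refining the subspaces $Q[\pi]\cap\pi^jQ$. The isomorphism class of $Q/Q_1$ depends only on the dimensions of the $Q_1\cap\pi^jQ$. It is therefore constant on each Schubert cell.

The fibres of $g$ are the schemes $X_{(\nu_2,\dots,\nu_e)}(Q/Q_1)$. By induction, $\mathcal R$ surjects onto their cohomology. So on each cell $\Gamma$ the sheaf $R^jg_*\Lambda$ is a quotient of a finite constant sheaf, with stalks of constant cardinality. Hence it is constant. It follows that $H^*_c(g^{-1}\Gamma)$ is free, lies in even degrees, and is generated over $\mathcal R$ by the top class of $\Gamma$.

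Now filter $\operatorname{Gr}$ by closed unions of cells, adding one cell at a time. The long exact sequences break up into short exact sequences. At each step the top class of the new cell extends to a class on $\operatorname{Gr}$, and the pullback of that class lies in $\mathcal R$. The lemma follows. ∎

Let $\mathcal P_i$ be the ring of polynomials $P(x;y;z)$ over $\Lambda$ which are symmetric in each of three groups of $i$, $h$ and $m-i$ variables. By Lemma 2.2 we may evaluate $P$ on the roots of $\mathcal A/\mathcal E_T$, $\mathcal B/\mathcal A$ and $\mathcal O^n/\mathcal B$. This gives a map $\mathcal P_i\to H^*(Y_i)$. Let $\mathsf H^\pm=\operatorname{pr}_{2*}\operatorname{pr}_1^*$ be the operators on $H^*(Y)$ defined by $\operatorname{Hk}^\pm$.

**Proposition 4.2.** *(i) The map $\mathcal P_i\to H^*(Y_i)$ is surjective, $H^*(Y_i)$ is free, and*
$$\sum_j\operatorname{rank}H^{2j}(Y_i)\,t^j=N_{h,i}(\lambda;t).$$
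*(ii) We have $\operatorname{Fr}^*P=P(qx;qy;qz)$, $\ \iota^*P=P(-z;-y;-x)$, and*
$$\mathsf H^+P=\sum_jP(x\setminus x_j;\,y;\,z\cup x_j),\qquad\mathsf H^-P=\sum_jP(x\cup z_j;\,y;\,z\setminus z_j).\tag{4.1}$$

*Proof.* The formulas for $\operatorname{Fr}^*$ and $\iota^*$ follow from the remark at the end of §2.

(i) Take $Q=\breve O^n/T_0\breve O^n$ and $\nu=(1^i,h,1^{m-i})$. Then $X_\nu(Q)$ is the fibre product over $Y_i$ of $\operatorname{Fl}(\mathcal A/\mathcal E_T)$ and $\operatorname{Fl}(\mathcal O^n/\mathcal B)$. Its transfer sends $1$ to the unit $i!\,(m-i)!$. So the transfer is surjective, and $H^*(Y_i)$ is a summand of $H^*(X_\nu(Q))$. By Lemma 2.2(ii), the transfer takes a polynomial in the Chern classes to its symmetrization. Lemma 4.1 now gives surjectivity and freeness.

Thus $\operatorname{Fr}^*$ acts on $H^{2j}(Y_i)$ by $q^j$, and there is no odd cohomology. This holds for every $a$, hence also with coefficients $\mathbb Z_\ell$. By the Grothendieck trace formula,
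$$\sum_j\operatorname{rank}H^{2j}(Y_i)\,q^{ej}=\#Y_i(\mathbb F_{q^e})=N_{h,i}(\lambda;q^e)$$
for all $e\ge1$. This proves (i).

(ii) We work over $Y$. On $\widetilde{\mathbb P}$ let $\zeta$ and $\zeta'$ be the first Chern classes of $\mathcal A_1/\mathcal A_0$ and $\mathcal B_1/\mathcal B_0$. Away from $\Theta$, the map $b$ is an isomorphism and $\zeta'=\zeta$. So $b_*\zeta'^k-\zeta^k$ is the Gysin image of a class on $\Theta$. Since $\Theta$ is defined by the global function $\pi$, such an image restricts to zero on $\Theta$. In particular $b_*\zeta'^k=\zeta^k$ on $\mathbb P(\mathcal A_1/\mathcal E_T)\subset\Theta$.

On $\operatorname{Hk}^+$, additivity of the power sums gives
$$p_k(\mathcal B_0/\mathcal A_0)=p_k(\mathcal B_1/\mathcal A_1)+\zeta^k-\zeta'^k,\qquad p_k(\mathcal O^n/\mathcal B_0)=p_k(\mathcal O^n/\mathcal B_1)+\zeta'^k .$$
So $\operatorname{pr}_1^*P$ is a polynomial in $\zeta'$ whose coefficients come from $\mathbb P(\mathcal A_1/\mathcal E_T)$. The map $b_*$ substitutes $\zeta$ for $\zeta'$, and the result is $P(\mathcal A_0/\mathcal E_T;\,y;\,z\cup\zeta)$. Lemma 2.2(ii) now gives the formula for $\mathsf H^+$. The formula for $\mathsf H^-=\iota^*\mathsf H^+\iota^*$ follows. ∎

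## §5. Computation of intersection numbers

Frobenius contracts a neighbourhood of $Y$. We use this to express the intersection number as a trace, in the spirit of [23]. Let $U_\rho\subset M$ be the preimage of $V_\rho$, and put
$$U=U_1,\qquad K=\bigcap_{\rho<1}U_\rho .$$
By Lemmas 3.1 and 3.3, $K$ is closed and quasi-compact, hence proper over $C$. Moreover $\Phi(K)\subset U\subset K$.

**Lemma 5.1.** *The restriction map $H^*(K)\to H^*(Y)$ is an isomorphism.*

*Proof.* By dévissage we may take $\Lambda=\mathbb F_\ell$. Fix a degree $j$ and put $H_\rho=H^j(U_\rho)$. This space is finite dimensional, because $U_\rho$ is smooth and quasi-compact. By Lemma 3.3(iii), the rank of $H_\rho\to H_{c\rho}$ depends only on $c\ge1$. Call it $R(c)$.

For composable linear maps one has $\operatorname{rk}(fg)+\operatorname{rk}(gh)\le\operatorname{rk}(g)+\operatorname{rk}(fgh)$. Hence
$$2R(c^k)\le R(c^{k-1})+R(c^{k+1}).$$
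So the differences $R(c^{k-1})-R(c^k)$ form a non-increasing sequence of non-negative integers, with sum at most $R(1)$. They vanish for $k>R(1)$. Thus $R(c^{R(1)})=\lim_{c'\to\infty}R(c')$ for every $c>1$. Letting $c$ tend to $1$, we see that $R(c)$ is constant for $c>1$.

It follows that the image $I_\rho$ of $H_{\rho'}\to H_\rho$ is independent of $\rho'<\rho$, and that the transition maps between the $I_\rho$ are bijective. Cohomology commutes with cofiltered limits of spatial diamonds [19, 14.9]. So $H^j(K)$ is the colimit of the $I_\rho$ for $\rho<1$, and $H^j(Y)$ is their colimit over all $\rho$. ∎

**Proposition 5.2.** *Put $\mathsf H=\mathsf H^++\mathsf H^-$. Then $\operatorname{Int}^r_h(L)=\operatorname{Tr}\big(\Phi^*\mathsf H^r\mid H^*(Y)\big)$.*

*Proof.* The operators $\mathsf H$ and $\Phi^*$ act on $H^*(K)$, compatibly with restriction to $Y$. By Lemma 5.1 and Proposition 4.2, $H^*(K)$ has a finite basis $(a_\nu)$ of classes of even degree.

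Let $\gamma$ be the pullback of $\delta$ under $\Phi\times\operatorname{id}:K\times U\to M\times M$. It is the class of the graph of $\Phi:K\to U$, and this graph is proper. By the Künneth formula, the image of $\gamma$ in $H^0_c(K\times U,\operatorname{pr}_2^*\omega)$ has the form
$$\gamma=\sum_\nu a_\nu\otimes b_\nu,\qquad b_\nu\in H_c^*(U,\omega).$$
For $a\in H^*(K)$, integration of $\gamma\cdot\operatorname{pr}_2^*a$ along $U$ gives
$$\Phi^*a=\sum_\nu a_\nu\int_Ub_\nu\,a.\tag{5.1}$$

Over $V_1$, the map $(c_0,c_r):\operatorname{Hk}^r\to K\times U$ is proper. The preimage of the graph is $\mathcal Z^r_h(L)$, and the pullback of $\gamma$ is $[\mathcal Z]$. By the projection formula,
$$\operatorname{Int}^r_h(L)=\sum_\nu\int_Uc_{r*}(c_0^*a_\nu\cdot c_r^*b_\nu)=\sum_\nu\int_Ub_\nu\cdot\mathsf H^ra_\nu .$$
By (5.1), the $\nu$-th term is the coefficient of $a_\nu$ in $\Phi^*\mathsf H^ra_\nu$. ∎

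*Proof of Theorem A.* Let $e_0,e_1$ be the standard basis of $\Lambda^2$. Send $P\in\mathcal P_i$ to $\sum_{|I|=i}P(x_I;y;x_{I^c})\otimes e_I$. Here $I\subset\{1,\dots,m\}$, and $e_I$ is the tensor with $e_1$ in the places $I$ and $e_0$ elsewhere. This identifies
$$\mathcal P=\bigoplus_i\mathcal P_i=\big(\Lambda[x_1,\dots,x_m]\otimes(\Lambda^2)^{\otimes m}\big)^{\mathfrak S_m}\otimes\Lambda[y]^{\mathfrak S_h}.$$
So $GL_2(\Lambda)$ acts on $\mathcal P$, preserving the polynomial degree. By (4.1), $\mathsf H^+$ and $\mathsf H^-$ are the actions of the two off-diagonal matrix units in $\mathfrak{gl}_2$.

The kernel of $\mathcal P\to H^*(Y)$ is stable under $\mathsf H^\pm$, and hence under their exponentials, since $m<\ell$. It is graded by $i$, so it is also stable under the diagonal torus. Therefore $GL_2(\Lambda)$ acts on each $H^{2j}(Y)$.

Let $w=\begin{pmatrix}0&1\\1&0\end{pmatrix}$. Then $\mathsf H$ is the action of $w$ as an element of the Lie algebra. By Proposition 4.2, $\Phi^*$ acts on $H^{2j}(Y)$ as the scalar $q^j$ if $\eta=1$. If $\eta=-1$, it acts as $(-q)^j$ times the group element $w$.

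Since $\ell$ is odd, $w$ is conjugate to $\operatorname{diag}(1,-1)$. On $H^*(Y_i)$ this matrix acts by $m-2i$ as an element of the Lie algebra, and by $(-1)^i$ as an element of the group. Proposition 5.2 therefore gives
$$\operatorname{Int}^r_h(L)=\sum_{i,j}\eta^i(m-2i)^r(\eta q)^j\operatorname{rank}H^{2j}(Y_i).$$
Now apply Proposition 4.2(i). ∎

## §6. Intersection numbers and representation densities

In this section $t=\eta q$ and $u=\eta X$. Put
$$N_h(u;\lambda)=\sum_iN_{h,i}(\lambda;t)\,u^i .$$
Identities between these polynomials may be proved by counting submodules, because such a proof is valid for infinitely many values of $t$.

For an integral hermitian lattice $S$ of rank $n'$, recall that
$$\alpha(S,L)=\lim_{N\to\infty}q^{-Nn(2n'-n)}\,\#\{x\in(S/\pi^NS)^n:\ (x,x)\equiv T_0\bmod\pi^N\}.$$
Theorem B follows from Theorem A and the identity
$$\operatorname{Den}_h(X,L)=N_h(\eta X;\lambda),\tag{6.1}$$
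which we now prove.

**Lemma 6.1.** *The identity (6.1) holds for $h=0$.*

*Proof.* Suppose first that $\eta=1$. We have to find the density of the pairs of maps $g:O^n\to O^{n+k}$ and $g':O^{n+k}\to O^n$ with $g'g=T_0$. Let the image of $g'$ be a given lattice of colength $i$ which contains $T_0O^n$. The set of such $g'$ has volume $q^{-i(n+k)}\prod_{j=1}^n(1-q^{-k-j})$. For each of them the density of the possible $g$ is $q^{in}$. Summing over the lattices gives the assertion.

Let $\eta=-1$. We use two known formulas, valid for all $p$ [15, §3.2 and Proposition 3.7.1]. The first is the functional equation
$$\operatorname{Den}_0(X,L)=(-X)^d\operatorname{Den}_0(X^{-1},L).$$
For the second, let $L(a)=L^\flat\perp\langle\pi^a\rangle$, where $a\ge0$ is at least as large as all the exponents $\lambda^\flat_j$ of $L^\flat$. Then
$$\operatorname{Den}_0(X,L(a+2))=X^2\operatorname{Den}_0(X,L(a))+(1-X)\operatorname{Den}_0(-qX,L^\flat).$$

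The polynomials $N_0(-X;\lambda)$ satisfy the same functional equation, by duality for finite modules. They also satisfy the same recursion. Indeed, a submodule of $Q^\flat\oplus O/\pi^{a+1}$ either contains the socle of the second summand, or is the graph of a homomorphism defined on a submodule of $Q^\flat$. This gives
$$N_0(u;\lambda^\flat,a+1)=u\,N_0(u;\lambda^\flat,a)+N_0(tu;\lambda^\flat),$$
and we apply this twice.

Let $\Delta_a$ be the difference of the two sides of (6.1) for $L(a)$. By induction on $n$ we have $\Delta_{a+2}=X^2\Delta_a$. Substituting this in the functional equations for $L(a+2)$ and $L(a)$ gives $\Delta_{a+2}=\Delta_a$. Hence $\Delta_a=0$. Every $L$ is of the form $L(a)$. ∎

We next treat all the $L_j$ at once. Let $\psi$ be an unramified additive character of $F_0$. By Fourier inversion,
$$\alpha(S,L)=\sum_b\psi(-\operatorname{tr}bT_0)\int_{S^n}\psi\big(\operatorname{tr}b\,(x,x)\big)\,dx,$$
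where $b$ runs over $\operatorname{Herm}_n(F)/\operatorname{Herm}_n(O_F)$, grouped into orbits under $GL_n(O_F)$. Each orbit contains a matrix $\operatorname{diag}(\pi^{-\mu_i})$, where $\mu$ is a partition with $l(\mu)\le n$ parts.

Let $s_\mu(L)$ be the sum of $\psi(-\operatorname{tr}bT_0)$ over this orbit. All matrices close to $T_0$ are equivalent to $T_0$. Averaging over them shows that $s_\mu(L)=0$ when $\mu_1$ is large. Put
$$G(X,y,L)=\sum_\mu s_\mu(L)\,(t^{-n}X)^{|\mu|}\,y^{l(\mu)} .$$
This is a polynomial of degree at most $n$ in $y$, and $G(X,0,L)=1$. Since $\int_{O_F}\psi(\pi^{-a}x\bar x)\,dx=t^{-a}$ for $a\ge0$, we have
$$\alpha(\langle1\rangle^{n+k-j}\perp\langle\pi\rangle^j,L)=G(t^{-k},t^j,L)\qquad(0\le j\le n+k).\tag{6.2}$$

**Proposition 6.2.** *With $u=\eta X$,*
$$G(X,y,L)=\sum_{h=0}^nu^h\prod_{i=0}^{h-1}(y-t^i)\prod_{i=h+1}^n(1-t^{-i}Xy)\;N_h(u;\lambda).$$

*Proof.* It suffices to prove this for $X=t^{-k}$, $k\geq0$. We regard all terms as functions of the integral lattice $L$ of rank $n$. The functions $N_0,\dots,N_n$ are linearly independent, since $N_h(u;1^j)$ is $0$ for $j<h$ and $1$ for $j=h$.

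We use the usual reduction formula for densities, obtained by integrating first over the embeddings of $L'$. It says that $\alpha(S,L'\perp L)$ is a linear combination of the $\alpha(S',L)$, where $S'$ runs over the orthogonal complements of the embeddings $L'\to S$. The coefficients are positive and independent of $L$.

Take $S$ unimodular of rank $n+k+j$ and $L'=\langle\pi\rangle^j$, with $j\le n$. The discriminant module of $S'$ is a subquotient of that of $L'$. So $S'\simeq L_{j'}\perp\langle1\rangle^k$ with $j'\le j$. The value $j'=j$ occurs, for a primitive embedding. By induction on $j$ and Lemma 6.1, $G(X,t^j,L)$ is therefore a linear combination of the functions $N_0(u;\lambda\cup1^{j'})$ with $j'\le j$. Goursat's description of the submodules of a direct sum gives
$$N_0(u;\lambda\cup1^{j'})=\sum_{h\le j'}u^h\,N_h(u;\lambda)\,N_h(u;1^{j'})\prod_{i=0}^{h-1}(t^h-t^i).$$
Hence $G(X,t^j,\cdot)$ lies in the span of $N_0,\dots,N_j$.

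By interpolation at $y=1,t,\dots,t^n$, we can write $G=\sum_{h=0}^nc^{(n)}_h(y)N_h$. The $c_h^{(n)}$ are polynomials of degree at most $n$, and $c^{(n)}_n$ vanishes at $1,t,\dots,t^{n-1}$.

To find its constant term, note that $u^hN_h$ is the sum over all $Q''\subset Q$ of $u^{\operatorname{length}Q''}\binom{\dim Q''/\pi Q''}{h}_t$. The $t$-binomial theorem gives
$$\sum_h(-u)^ht^{h(h-1)/2}N_h=1=G(X,0,L).$$
So $c^{(n)}_n(0)=(-u)^nt^{n(n-1)/2}$, and therefore
$$c_n^{(n)}(y)=u^n\prod_{i=0}^{n-1}(y-t^i).$$

Finally, apply the reduction formula with $L'=\langle1\rangle$ to the lattices in (6.2), with $j<n+k$. The density of the representations of $\langle1\rangle$ is $1-t^{-(n+k-j)}$. So for $L^\flat$ of rank $n-1$ we have the polynomial identity
$$G(X,y,\langle1\rangle\perp L^\flat)=(1-t^{-n}Xy)\,G(X,y,L^\flat).$$
Adding $\langle1\rangle$ does not change the $N_h$, and $N_n$ vanishes on such lattices. Hence $c_h^{(n)}=(1-t^{-n}Xy)\,c_h^{(n-1)}$ for $h<n$. Induction on $n$ completes the proof. ∎

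*Proof of Theorem B.* Put $y=t^j$ in Proposition 6.2. The terms with $h>j$ vanish, and we find that the $N_h(\eta X;\lambda)$ solve the system (0.1). This proves (6.1). Hence
$$q^{(d-h)s}\operatorname{Den}_h(q^{-2s},L)=\sum_i\eta^iN_{h,i}(\lambda;\eta q)\,q^{(d-h-2i)s}.$$
Differentiate $r$ times and compare with Theorem A. ∎

The functions $\alpha_0,\dots,\alpha_n$ of $L$ are linearly independent for generic $X$. So the validity of Theorem B for all $r$ and all $L$ determines the coefficients of $\operatorname{Den}_h$ in terms of the $\alpha_j$.

**Corollary 6.3.** *Let $p$ be odd, $\eta=-1$, and $d\not\equiv h\bmod2$. Let $Z(x_j)$ be the special divisors on the unitary Rapoport–Zink space $\mathcal N_n^{[h]}$ of signature $(1,n-1)$ and type $h$. Then*
$$\operatorname{Int}^1_h(L)=2\,\chi\big(\mathcal N_n^{[h]},\ \mathcal O_{Z(x_1)}\otimes^{\mathbb L}\dots\otimes^{\mathbb L}\mathcal O_{Z(x_n)}\big).$$

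*Proof.* At $X=1$ the off-diagonal coefficients in (0.1) vanish, and the diagonal ones do not. Since $\operatorname{Den}_h(X,L_h)=1$, the $h$-th diagonal coefficient at $X=1$ is $\alpha(L_h,L_h)$. Also $\alpha(L_j,L)=0$ unless $j\equiv d\bmod2$. So Theorem B gives
$$\tfrac12\operatorname{Int}^1_h(L)=-\operatorname{Den}_h'(1,L)=-\frac{\alpha_h'(1,L)}{\alpha(L_h,L_h)}+\sum_{j<h,\ j\equiv d\ (2)}\kappa_j\,\alpha(L_j,L),$$
with constants $\kappa_j$ independent of $L$. This expression vanishes for $L=L_j$ with $j<h$ and $j\equiv d$. These conditions determine the $\kappa_j$, and they define the modified derivative $\partial\mathrm{Den}_{n,h}(L)$ of [3]. By [15] for $h=0$, and by [16] in general, that quantity equals the Euler–Poincaré characteristic. ∎

The factor $2$ is accounted for by the two signs of the leg. They contribute equally, since $w\mathsf H^+w=\mathsf H^-$.

**Example 6.4.** Let $n=2$, $h=1$, $\eta=-1$, and $\lambda=(b,a)$ with $b\ge a$ and $b\geq1$. For one leg and $d$ even, this is the case of the Drinfeld half plane. Put $\beta_r(e)=\sum_{i=0}^{e-1}(-1)^i(e-1-2i)^r$. Counting submodules gives
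$$\operatorname{Int}^r_1(L)=\sum_{k=0}^{a}q^k\beta_r(d-2k)-\sum_{k=0}^{a-1}q^{k+1}\beta_r(d-2k).$$
For $r=1$ and $d$ even this equals $a+b-2(q+\dots+q^a)$, which is twice the number found by Sankaran [18].

## §7. Intersection numbers and Fourier coefficients

Let $E/E_0$, $\Sigma$, $(h_v)$ and $T$ be as in the introduction. For $v\notin\Sigma$ let $T_v$ be the hermitian lattice with Gram matrix $T$, and let $d_v=\operatorname{ord}_v\det T$.

Up to a constant, $\alpha_j(q_v^{-2s},T_v)$ is the value at the identity of the $T$-th Whittaker function on $U(n,n)(E_{0,v})$ of the standard section attached to $L_j$ [13, II, §10]. By (0.1), $\operatorname{Den}_{h_v}(q_v^{-2s},T_v)$ is therefore the corresponding value for a section which does not depend on $T$. For $h_v=0$ this is the normalized spherical section. A nonsingular Fourier coefficient of a Siegel Eisenstein series is the product of its local Whittaker functions. For these sections, the normalized factor outside $\Sigma$ is
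$$\mathcal W_T(s)=\prod_{v\notin\Sigma}q_v^{(d_v-h_v)s}\operatorname{Den}_{h_v}(q_v^{-2s},T_v).\tag{7.1}$$

*Proof of Theorem C.* If $d_v=h_v=0$, the factor at $v$ in (7.1) is $1$. Correspondingly $\operatorname{Int}^0_0(T_v)=1$, and $\operatorname{Int}^{r}_0(T_v)=0$ for $r>0$. So the product (7.1) and the sum in the theorem are both finite. Apply the Leibniz rule to (7.1), and use Theorem B at each place. ∎

The right side of Theorem C is the arithmetic degree of a cycle whose $r$ legs range independently over the places outside $\Sigma$. We do not give a geometric interpretation of the higher derivatives of the factors at the places in $\Sigma$.
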